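\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{thr}{Theorem}
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{obs}[thr]{Observation}

\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
\newtheorem{ex}[thr]{Example}

\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\F{\mathcal{F}}
\def\Oc{\mathcal{O}}
\def\Rc{\mathcal{R}}
\def\Sc{\mathcal{S}}
\def\eps{\varepsilon}

\begin{document}

\title{How hard is the border rank?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Shitov, tensor rank over an integral domain is exactly as hard as the solvability of polynomial equations. We determine the complexity of \textit{border rank}, for which even NP-hardness was open. Over every field, border rank is polynomial time equivalent to the \textit{approximate} solvability of polynomial equations, and this holds already for the question whether a concise $r\times r\times r$ tensor has border rank $r$. Hence border rank is NP-hard over every field and $\exists\mathbb{R}$-complete over the reals. The construction also gives tensors whose optimal approximate decompositions all have exponential order. Finally, we extend Shitov's theorem on the usual rank from integral domains to all commutative rings.
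\end{abstract}

\maketitle

\section{Introduction}

A limit of tensors of rank $r$ can have rank greater than $r$. The \textit{border rank} of $T$ is the least $r$ for which $T$ is such a limit. This notion came to computer science with the matrix multiplication algorithm of Bini, Capovani, Romani, and Lotti~\cite{BCRL}, and it has been central to algebraic complexity ever since~\cite{BCS}. In geometry, it describes the secant varieties of Segre varieties.

The complexity of the usual rank is well understood. H\r{a}stad~\cite{Hast} proved its NP-hardness over $\mathbb{Q}$ and finite fields, and Hillar and Lim~\cite{HL} treated $\mathbb{R}$ and $\mathbb{C}$. Shitov~\cite{Shi} showed that rank over any integral domain is polynomial time equivalent to the solvability of polynomial systems over that domain; for fields, this was also proved by Schaefer and \v{S}tefankovi\v{c}~\cite{SS}. Later, rank was shown to be NP-hard to approximate within some constant factor~\cite{BIJL, Swe}.

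Much less is known about border rank. It is a special case of the \textit{approximate polynomial satisfiability} problem, which Guo, Saxena, and Sinhababu~\cite{GSS} showed to be NP-hard and in PSPACE, and which has recently been placed in the counting hierarchy~\cite{AHPS, AGOS, BSTW}. Several other closure problems are NP-hard, including border completion rank~\cite{BIJL}, slice rank, and the containment of orbit closures of tensors~\cite{BILPS}. The authors of~\cite{BILPS} point out that the complexity of border rank itself is unknown. To our knowledge, its NP-hardness has not been proved over any field.

We show that border rank is as hard as the general problem of approximate satisfiability, so it is related to approximate solutions in the same way as rank is related to exact ones. We also remove the assumption on zero divisors from the main theorem of~\cite{Shi}.

\section{Main results and their corollaries}

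All tensors in this paper are three-dimensional arrays, and all rings are commutative and unital. The \textit{rank} of $T$ over a ring $\Sc$ is the least number of tensors $a\otimes b\otimes c$, with $a,b,c$ vectors over $\Sc$, that sum to $T$. The matrices obtained by fixing the first, second, or third index are the $1$-, $2$-, or $3$-\textit{slices} of $T$. A tensor over a field is \textit{concise} if its slices of each kind are linearly independent.

Let $\F$ be a field, and let $\Oc=\F[[\eps]]$. An \textit{approximate decomposition} of $T$ with $r$ terms and of \textit{order} $h$ is a congruence
\begin{equation}\label{eqbr}
\sum_{\nu=1}^r A_\nu\otimes B_\nu\otimes C_\nu\equiv\eps^hT\pmod{\eps^{h+1}},
\end{equation}
where $A_\nu,B_\nu,C_\nu$ are vectors over $\Oc$ or, equivalently, over $\F[\eps]$. The least possible $r$ is the \textit{border rank} of $T$ over $\F$, see~\cite[Chapter~15]{BCS}. An \textit{approximate solution} over $\F$ of a system $f(x)=y$, where $f=(f_1,\ldots,f_p)$ are polynomials and $y\in\F^p$, is a vector $x$ over $\F((\eps))$ such that $f(x)\in y+\eps\Oc^p$. Thus $T$ has border rank at most $r$ exactly when the equations for a decomposition of $T$ with $r$ terms have an approximate solution.

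If $\F$ is algebraically closed, an approximate solution exists if and only if $y$ lies in the Zariski closure of the image of $f$, see~\cite{GSS, LL}. For $\F=\mathbb{R}$, the same holds with the Euclidean closure, by semialgebraic curve selection. In these cases, our definition of border rank agrees with the geometric one.

\begin{ex}
The system $x_1x_2=1$, $x_2=0$ has no solution, but $(\eps^{-1},\eps)$ is an approximate one. Similarly, the tensor with slices
$$\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix}$$
has rank three and border rank two.
\end{ex}

Our main result is the following.

\begin{thr}\label{thmain}
There is a polynomial time algorithm that, given polynomials $f_1,\ldots,f_p$ with integer coefficients, returns an integer $r$ and an $r\times r\times r$ array $\mathcal{T}(y)$ with entries in $\{0,\pm1,y_1,\ldots,y_p\}$ with the following property. For every field $\F$ and every $y\in\F^p$, the tensor $\mathcal{T}(y)$ is concise, and these conditions are equivalent:

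\noindent (1) the system $f_1=y_1,\ldots,f_p=y_p$ has an approximate solution over $\F$;

\noindent (2) the border rank of $\mathcal{T}(y)$ over $\F$ is at most $r$.
\end{thr}

Over an algebraically closed field, this says that the closure of the image of $f$ is, as a set, the intersection of the cone over a secant variety of polynomial size with an affine subspace. In terms of complexity, we get the following description.

\begin{thr}\label{theq}
Let $\Rc$ be a subring of a field $\F$. The following problems are polynomial time equivalent:

\noindent (1) given $r$ and a tensor over $\Rc$, decide if its border rank over $\F$ is at most $r$;

\noindent (2) the same problem for concise $r\times r\times r$ tensors;

\noindent (3) given integer polynomials $f_1,\ldots,f_p$ and $y\in\Rc^p$, decide if $f(x)=y$ has an approximate solution over $\F$.
\end{thr}

If $\Rc$ is a number field or a finite field, then allowing the $f_i$ to have coefficients in $\Rc$ does not change the complexity, see Observation~\ref{obsalg}. So, for algebraically closed $\F$, border rank is equivalent to the problem of Guo, Saxena, and Sinhababu.

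A concise $r\times r\times r$ tensor has border rank at least $r$, and problem~(2) asks to recognize the tensors of \textit{minimal border rank}. Their classification is a well-known open problem, see~\cite[Problem~15.2]{BCS} and~\cite{JLP}. Recognizing the concise $r\times r\times r$ tensors of rank $r$ amounts to a simultaneous diagonalization, but the border version turns out to be hard.

\begin{cor}\label{cornp}
Border rank is NP-hard over every field, even for concise $r\times r\times r$ tensors with entries $0,\pm1$ and the threshold $r$.
\end{cor}

\begin{cor}\label{correal}
Deciding if a rational tensor has border rank at most $r$ over $\mathbb{R}$ is $\exists\mathbb{R}$-complete, that is, equivalent to the existential theory of the reals.
\end{cor}

\begin{cor}\label{corq}
The solvability of Diophantine equations in $\mathbb{Q}$ reduces in polynomial time to border rank over $\mathbb{Q}$.
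\end{cor}

The recent preprint~\cite{OAI} gives a negative solution to Hilbert's tenth problem over $\mathbb{Q}$. Granted this result, which we do not use elsewhere, border rank over $\mathbb{Q}$ is undecidable.

Our reduction also controls the order of decompositions. Lehmkuhl and Lickteig~\cite{LL} proved that a complex $r\times r\times r$ tensor of border rank $r$ has a decomposition~\eqref{eqbr} of order $2^{O(r^2)}$. Ganesh, Koiran, and Oliveira~\cite{GKO} obtained polynomial bounds for special classes of tensors. No such bound holds in general.

\begin{thr}\label{thorder}
For every $n\geqslant1$ and $r=225n+315$, there is a concise $r\times r\times r$ tensor with entries $0,\pm1$ such that, over every field, its border rank is $r$ and all its approximate decompositions with $r$ terms have order at least $2^n$.
\end{thr}

Our last result concerns the usual rank. When $\Rc\subseteq\Sc$ are integral domains, it is the main theorem of~\cite{Shi}.

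\begin{thr}\label{thring}
Let $\Rc$ be any commutative ring. Given polynomials over $\Rc$, one can construct in polynomial time a tensor $T$ over $\Rc$ and an integer $r$ such that, for every commutative $\Rc$-algebra $\Sc$, the polynomials have a common zero over $\Sc$ if and only if $T$ has rank at most $r$ over $\Sc$.
\end{thr}

We do not settle the analogue of Theorem~\ref{thmain} for symmetric border rank, and we prove nothing on approximating border rank within a constant factor.

\medskip

In Section~3, we deduce Theorem~\ref{theq} and the corollaries from Theorem~\ref{thmain}. In Section~4, we encode approximate solutions by deformations of a planar configuration, using an infinitesimal form of the von Staudt constructions known from Mn\"ev's universality theorem~\cite{Mnev}. In Section~5, we prove Theorems~\ref{thmain} and~\ref{thorder}. Our starting point there is the known fact that a sum of tangent vectors at $r$ points of the Segre variety has border rank at most $r$ if these points satisfy a linear relation with non-zero coefficients. It is the source of the \textit{wild} examples of Buczy\'nska and Buczy\'nski~\cite{BB}, see also~\cite{HMV}. We choose the points so that every approximate decomposition has to converge to them, and we add a term that can be produced only by deforming the configuration. Section~6 contains the proof of Theorem~\ref{thring}.

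\section{Preliminaries}

We use the Turing model and many-one reductions. As in~\cite{Shi}, the elements of $\Rc$ are encoded by strings so that the ring operations take polynomial time, while nothing is assumed of $\F$ or $\Sc$. Polynomials are written as sums of monomials with exponents in unary. In Theorem~\ref{thmain}, they may also be given by arithmetic circuits with the constant $1$ and the operations $+,-,\times$.

\begin{proof}[Proof of Theorem~\ref{theq}]
Theorem~\ref{thmain} reduces (3) to (2), which is a special case of (1). In (1), we may assume that $r$ does not exceed the number of entries of the tensor. Then the equations for a decomposition form an instance of (3) of polynomial size.
\end{proof}

\begin{obs}\label{obsalg}
If $\Rc$ is a fixed number field or finite field, then the approximate solvability of systems with coefficients in $\Rc$ reduces to problem~(3).
\end{obs}

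\begin{proof}
Let $\vartheta$ generate $\Rc$ over the prime field, and let $\mu$ be an integer polynomial having $\vartheta$ as a simple root. After clearing denominators, the system reads $F_i(\vartheta,x)=0$, where the $F_i(w,x)$ are integer polynomials of degree at most $D\geqslant1$ in $x$. Consider the system
$$F_i(w,x)=0,\qquad w=\vartheta,\qquad \mu(w)x_k^D=0\qquad\text{for all }i,k.$$
An approximate solution of the initial system gives one of the new system with $w=\vartheta$. Conversely, for an approximate solution of the new system, $\mu(w)$ is $w-\vartheta$ times a unit of $\Oc$. So the product of $w-\vartheta$ with any monomial in $x$ of degree at most $D$ lies in $\eps\Oc$, and hence so does $F_i(w,x)-F_i(\vartheta,x)$.
\end{proof}

A bar will denote reduction modulo $\eps$, and $X$ is called a \textit{lift} of $\overline X$. If an approximate solution has all coordinates in $\Oc$, then its reduction is an exact solution. The hardness statements in the corollaries follow from this remark.

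\begin{proof}[Proof of Corollary~\ref{cornp}]
Encode an instance of 3-SAT by the equations $x_i^2-x_i=0$ and, for each clause, an equation saying that a product of three factors of the form $x_i$ or $1-x_i$ vanishes. Since $x_i^2-x_i\in\Oc$ implies $x_i\in\Oc$, this system has an approximate solution if and only if the instance is satisfiable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{correal}]
It is $\exists\mathbb{R}$-hard to decide if integer quadratic polynomials in $x_1,\ldots,x_n$ have a common zero in the closed unit ball~\cite{Sch}. We add the equation $x_0^2+\ldots+x_n^2=1$, which forces every real approximate solution to lie in $\Oc^{n+1}$. This proves the hardness.

The membership in $\exists\mathbb{R}$ is a standard argument. Let $g(x)$ be the squared distance from $T$ to a sum of $r$ simple tensors with unknown factors $x$. By singly exponential quantifier elimination~\cite[Chapter~14]{BPR}, the image of $g$ is described by univariate integer polynomials whose coefficients have at most exponential bit length. So $\inf g$ is either zero or greater than $2^{-2^N}$, where $N$ is a fixed polynomial in the input length. The inequality $g(x)<2^{-2^N}$ can be written with $N$ squarings.
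\end{proof}

\begin{proof}[Proof of Corollary~\ref{corq}]
For every variable $x$ of a given equation, we add the equations $x(v^2-2)-u=0$ and $u^2+v^2+w_1^2+\ldots+w_4^2=5$ in six new variables. Any rational $x$ extends to a solution: take $v$ close to $\sqrt2$ and apply the four squares theorem. In an approximate solution over $\mathbb{Q}$, we have $u,v\in\Oc$, and $v^2-2$ is a unit of $\Oc$. Therefore $x\in\Oc$.
\end{proof}

We will often use the following elementary facts.

\begin{lem}\label{lemlift}
Let $X_1,\ldots,X_k\in\Oc^n$ have linearly independent reductions.

\noindent (1) If an $\F((\eps))$-linear combination of the $X_i$ lies in $\Oc^n$, its coefficients lie in $\Oc$.

\noindent (2) Any linear map $\varphi:\F^n\to\F^q$ has a lift $\varphi':\Oc^n\to\Oc^q$ that sends the $X_i$ to prescribed lifts of the vectors $\varphi(\overline{X_i})$.

\noindent (3) If $\Lambda$ is the intersection of $\Oc^n$ with a $d$-dimensional subspace of $\F((\eps))^n$, then $\dim\overline\Lambda=d$. Any elements of $\Lambda$ whose reductions span $\overline\Lambda$ generate $\Lambda$ over $\Oc$.
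\end{lem}

\begin{proof}
The $X_i$ extend to a basis of $\Oc^n$, which gives (1) and (2). The module $\Oc^n/\Lambda$ is torsion free, so $\Lambda$ is a direct summand of rank $d$. Together with (1), this gives (3).
\end{proof}

\section{Deformations of planar configurations}

Approximate solutions may have poles. We first pass to a problem in which all unknowns are infinitesimal, so that errors do not grow during a computation.

\begin{defn}
A \textit{local system} in the variables $\xi_1,\ldots,\xi_N$ is a list of conditions of the forms
$$\xi_c=\xi_a+\xi_b,\qquad \xi_c=-\xi_a\xi_b,\qquad \xi_a=\eta t,$$
where the \textit{constants} $\eta$ belong to $\F$. For a non-zero $t\in\eps\Oc$, a \textit{solution at scale} $t$ is a vector in $(\eps\Oc)^N$ that satisfies these conditions modulo $\eps t$.
\end{defn}

\begin{lem}\label{lemlocal}
Given integer polynomials $f_1,\ldots,f_p$, one can construct in polynomial time a local system with constants $0,1,y_1,\ldots,y_p$ such that, for all $\F$ and $y\in\F^p$, it has a solution at some scale if and only if $f(x)=y$ has an approximate solution.
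\end{lem}

\begin{proof}
Take a circuit computing $f$. Assign the degree one to the variables and to the constant $1$, let a sum or difference have the larger of the degrees of its arguments, and let degrees add in products. Replace every gate $g$ of degree $d$ by $x_0^d\,g(x_1/x_0,\ldots,x_n/x_0)$. The constant $1$ becomes $x_0$, products remain products, and in a sum or difference one argument may have to be multiplied by a power of $x_0$. These powers are computed by repeated squaring. If $D$ is the largest degree of an output, we get a circuit of polynomial size, with no constants, that computes $x_0^D$ and all the polynomials $F_i=x_0^Df_i(x_1/x_0,\ldots,x_n/x_0)$.

We introduce a variable for each gate of this circuit, including the inputs. The conditions of a local system can express zero, sums, differences, and hence products. So we can write down the definitions of all gates, and we add the conditions $x_0^D=t$ and $F_i=y_it$.

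In a solution at scale $t$, induction shows that every variable is congruent modulo $\eps t$ to the true value of its gate. So $x_0^D\in t(1+\eps\Oc)$ and $F_i\in t(y_i+\eps\Oc)$, and $(x_1/x_0,\ldots,x_n/x_0)$ is an approximate solution. Conversely, given an approximate solution $x$, we evaluate the circuit at $(\eps^k,\eps^kx)$ for a large $k$ and take $t=\eps^{kD}$.
\end{proof}

Let $u_0,u_1,u_2$ be the standard basis of $\F^3$.

\begin{defn}\label{defconf}
The \textit{configuration} of a local system consists of a set $I$ of \textit{labels}, a vector $v_s\in\F^3$ for each $s\in I$, and a list of triples of labels.

\noindent (1) There are labels $E_0,\ldots,E_4$ with vectors $u_0$, $u_1$, $u_2$, $u_0-u_1$, $u_1-u_2$, and triples $(E_0,E_1,E_3)$, $(E_1,E_2,E_4)$.

\noindent (2) A variable $\xi_a$ gives labels $P_a,Q_a,R_a$ with vectors $u_0,u_1,u_0$, and triples
$$(P_a,E_0,E_1),\ (Q_a,E_1,E_2),\ (R_a,E_0,E_2),\ (P_a,R_a,E_4),\ (R_a,Q_a,E_3).$$

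\noindent (3) A condition $\xi_c=\xi_a+\xi_b$ gives a new label $U$ with vector $u_0$, and triples $(U,P_a,E_2)$, $(U,R_b,E_1)$, $(P_c,U,E_4)$.

\noindent (4) A condition $\xi_c=-\xi_a\xi_b$ gives the triple $(R_c,P_a,Q_b)$.

\noindent (5) A condition $\xi_a=\eta t$ gives the triple $(P_a,E_0,E_2)$.

We number the triples by $j=1,\ldots,m$. The \textit{defect} $d_j\in\F^3$ equals $\eta u_1$ in case~(5) and zero otherwise. For a non-zero $t\in\eps\Oc$, a \textit{deformation at scale} $t$ is a family of lifts $V_s\in\Oc^3$ of the vectors $v_s$ such that
\begin{equation}\label{eqdef}
V_i-td_j\in\Oc V_k+\Oc V_l+\eps t\,\Oc^3
\end{equation}
whenever $(i,k,l)$ is the $j$th triple.
\end{defn}

\begin{obs}\label{obsconf}
If $(i,k,l)$ is the $j$th triple, then $v_k,v_l$ are linearly independent, and $v_i=v_k+\theta_jv_l$ with $\theta_j\in\{0,1\}$. If $w\in\F^I$ satisfies $w_i=w_k+\theta_jw_l$ for all triples and vanishes at $E_0,E_1,E_2$, then $w=0$.
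\end{obs}

\begin{proof}
The first assertion is seen from the list. For the second one, use the triples in~(1), the first three triples in~(2), and the first triple in~(3).
\end{proof}

\begin{lem}\label{lemconf}
A local system has a solution at scale $t$ if and only if its configuration has a deformation at scale $t$.
\end{lem}

\begin{proof}
For $\xi\in(\eps\Oc)^N$, consider the family with $V_s=v_s$ for $s=E_0,\ldots,E_4$ and
\begin{equation}\label{eqstand}
\begin{gathered}
V_{P_a}=u_0+\xi_au_1,\qquad V_{Q_a}=u_1+\xi_au_2,\qquad V_{R_a}=u_0+\xi_au_2,\\
V_U=u_0+\xi_au_1+\xi_bu_2.
\end{gathered}
\end{equation}
It satisfies~\eqref{eqdef} for the triples in (1) and (2) and for the first two triples in (3). For the remaining triples in (3), (4), (5), the condition~\eqref{eqdef} says that $\xi_c\equiv\xi_a+\xi_b$, $\xi_c\equiv-\xi_a\xi_b$, $\xi_a\equiv\eta t$ modulo $\eps t$, respectively. So it suffices to bring an arbitrary deformation to this form.

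A deformation remains one if we change its vectors modulo $\eps t$, multiply them by elements of $1+\eps\Oc$, or apply a lift of the identity matrix to all of them. We therefore compute modulo $\eps t$ and assume $V_s=v_s$ for $s=E_0,E_1,E_2$. By the triples in (1), $V_{E_3}$ is a combination of $u_0,u_1$, and $V_{E_4}$ is a combination of $u_1,u_2$. A diagonal matrix and a rescaling now give $V_s=v_s$ for $s=E_0,\ldots,E_4$. We rescale $V_{P_a},V_{R_a},V_U$ to have the coefficient $1$ at $u_0$, and $V_{Q_a}$ to have the coefficient $1$ at $u_1$. The first three triples in (2) give
$$V_{P_a}=u_0+\xi_au_1,\qquad V_{Q_a}=u_1+\xi_a'u_2,\qquad V_{R_a}=u_0+\xi_a''u_2$$
with $\xi_a,\xi_a',\xi_a''\in\eps\Oc$, and the other two give $\xi_a=\xi_a''=\xi_a'$. Finally, the first two triples in (3) show that $V_U$ is as in~\eqref{eqstand}.
\end{proof}

\section{Proof of Theorem~\ref{thmain}}

In this section, we fix a configuration as in Definition~\ref{defconf}. We attach a graph to each triple, and the edges of these graphs will correspond to the terms of a decomposition. We use one more label $\circ$, with $v_\circ=0$. It occurs in every graph and serves to make all triples deform at the same scale.

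Let $\A_0$ be the space obtained from $\F^3$ by adjoining two basis vectors $g_s',g_s''$ for each $s\in I\cup\{\circ\}$ and three basis vectors $q_{j1},q_{j2},q_{j3}$ for each $j$. The \textit{path of} $s$ consists of three consecutive directed edges $[s]'$, $[s]''$, $[s]$, to which we assign the vectors
$$a_{[s]'}=g_s',\qquad a_{[s]''}=g_s'',\qquad a_{[s]}=v_s-g_s'-g_s''.$$
The edges of these paths are called \textit{common}.

\begin{defn}
Let $(i,k,l)$ be the $j$th triple. The directed graph $G_j$ has its vertices in $\A_0$, and the vector $a_e$ of an edge $e$ is its head minus its tail. We draw the path of $k$ from $0$ to $v_k$, the path of $l$ from $v_k$ to $v_k+v_l$, the path of $i$ from $0$ to $v_i$, and the path of $\circ$ from $0$ to $0$. Since $v_i$ equals $v_k$ or $v_k+v_l$, this gives $11$ vertices and $12$ edges. We add the vertices $q_{j1},q_{j2},q_{j3}$, called the \textit{apexes}, and join them to each other and to the $11$ earlier vertices. These $36$ new edges are called \textit{private}, and they are directed arbitrarily.
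\end{defn}

The $14$ vertices of $G_j$ are affinely independent. Hence the vectors $a_e$ of any spanning tree form a basis of the space $\A_j=\operatorname{span}\{a_e:e\in G_j\}$. A common edge is regarded as the same edge in all graphs where it occurs, and a private edge belongs to one graph only. Let $Z$ be the set of all edges, and let
\begin{equation}\label{eqr}
r=|Z|=3(|I|+1)+36m.
\end{equation}
The edges $[s]'$, $[s]''$ and the edges joining $0$ to an apex are called \textit{auxiliary}. These edges and $[E_0],[E_1],[E_2]$ are called \textit{basic}; the vectors of the basic edges form a basis of $\A_0$.

A \textit{flow} is a vector $z\in\F^Z$ whose restriction to every $G_j$ is a circulation. By affine independence, this means that $\sum_{e\in G_j}z_ea_e=0$ for all $j$. Let $\B_0$ be the dual of the space of flows, and let $b_e\in\B_0$ be the functional $z\mapsto z_e$. The matrices $p_e=a_e\otimes b_e$ satisfy
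\begin{equation}\label{eqrel}
\sum_{e\in G_j}p_e=0\qquad\text{for }j=1,\ldots,m.
\end{equation}
Let $\tau_j$ be the spanning tree of $G_j$ formed by the edges at $q_{j1}$. Its edges are private, so any values prescribed outside $\tau=\tau_1\cup\ldots\cup\tau_m$ extend to a unique flow. Thus the $b_e$ with $e\notin\tau$ form a basis of $\B_0$, and every circulation on one graph $G_j$ extends to a flow. In particular, all the $b_e$ are non-zero.

\begin{defn}\label{deft}
Let $\A$ be obtained from $\A_0$ by adjoining basis vectors $\alpha_e$, and $\B$ from $\B_0$ by adjoining basis vectors $\beta_e$, where $e\in Z$. The $3$-slices of the tensor $T$ are the matrices $p_e\in\A\otimes\B$ for $e\in Z$, and the matrices
$$M_j=d_j\otimes b_{[i]}+\sum_{e\in G_j}(\alpha_e\otimes b_e+a_e\otimes\beta_e)$$
for $j=1,\ldots,m$, where $i$ is the first label of the $j$th triple. We write $T=\sum_e p_e\otimes\gamma_e+\sum_jM_j\otimes\gamma_j$, where the $\gamma$'s form a basis of the third factor.
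\end{defn}

In the bases chosen above, all $a_e$ and $b_e$ have coordinates $0,\pm1$ that do not depend on $\F$. So every entry of $T$ is $0$, $\pm1$, or a constant of the local system.

Let $L$ be the span of the $3$-slices of $T$, and let $W_j=\operatorname{span}\{p_e:e\in G_j\}$. We regard matrices as linear maps $\B^*\to\A$, and flows as elements of $\B^*$ that vanish at all $\beta_e$.

\begin{lem}\label{lemslices}
Let $N\in L$ and $f\in Z$.

\noindent (a) All linear relations among the $3$-slices of $T$ follow from~\eqref{eqrel}. In particular, $\dim L=r$, $\dim W_j=47$, and $M_j\notin W_j$.

\noindent (b) If $N\in\A\otimes b_f+a_f\otimes\B$, then $N$ is a multiple of $p_f$.

\noindent (c) If $N$ has rank one, then $N$ is a multiple of some $p_e$.

\noindent (d) If $Nz\in\A_j$ for all flows $z$ vanishing on $G_j$, then $N\in W_j+\F M_j$.
\end{lem}

\begin{proof}
We write $N=\sum_j\mu_jM_j+\sum_e\lambda_ep_e$ and begin with three remarks.

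\textit{Step 1.} A triangle of $G_j$ is \textit{private} if it has at least two apexes. The unit circulation around such a triangle $\Delta$, extended by zeros, is a flow $z_\Delta$, and
\begin{equation}\label{eqtri}
Nz_\Delta=\mu_j\sum_{e\in\Delta}\pm\alpha_e+\sum_{e\in\Delta}\pm\lambda_ea_e,
\end{equation}
where the signs are those of $z_\Delta$. The second sum vanishes if and only if $\lambda$ is constant on $\Delta$. Every vector in $\A_j$ is a unique combination of the vertices of $G_j$ with coefficients summing to zero; its \textit{support} is the set of vertices with non-zero coefficients. If the second sum in~\eqref{eqtri} is non-zero, its support consists of at least two vertices of $\Delta$. So it involves an apex of $G_j$, and it lies in no $\A_{j'}$ with $1\leqslant j'\leqslant m$, $j'\neq j$.

\textit{Step 2.} Suppose that $Nz_\Delta=0$ for all private triangles of $G_j$ that avoid a given edge $f$. Then $\mu_j=0$, and $\lambda$ is constant on each of these triangles. We claim that $\lambda$ is constant on the private edges of $G_j$ other than $f$. If $f$ does not join two apexes, then $\lambda$ is constant on the triangle of apexes, and any other private edge $e\neq f$ lies in two private triangles, one of which avoids $f$. If $f$ joins, say, $q_{j1}$ and $q_{j2}$, we use the triangles $xq_{j1}q_{j3}$ and $xq_{j2}q_{j3}$, which share an edge, for all vertices $x$ that are not apexes. This proves the claim.

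Subtracting a multiple of the $j$th relation~\eqref{eqrel}, we can make $\lambda$ vanish on the private edges of $G_j$ other than $f$. This does not affect the private edges of other graphs. If $Nz_\Delta=0$ for all private triangles of $G_j$, we can take $f$ to be common, so that no private edge is excepted.

\textit{Step 3.} Let $Z_f$ consist of $f$ and all common edges. The vectors $a_e$ with $e\in Z_f$ are pairwise non-collinear by their definition. For a common edge $e\neq f$, we build a flow with $z_e=1$ by closing $e$ to a triangle in every graph containing $e$, through an apex that is not an end of $f$. This flow vanishes on $Z_f\setminus\{e\}$ and on all graphs not containing $e$. Since $b_f\neq0$, the vectors $b_e$ with $e\in Z_f$ are linearly independent.

\textit{Proof of (a).} If $N=0$, then Step~2 leaves a relation among the $p_e$ with $e$ common. It is trivial by Step~3. The $m$ relations~\eqref{eqrel} are independent, so $\dim L=r$.

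\textit{Proof of (b).} For a private triangle $\Delta$ avoiding $f$, we have $Nz_\Delta\in\F a_f$. If this vector were non-zero, Step~1 would show that $f$ is a private edge of the same graph with both ends in $\Delta$, a contradiction. So Step~2 gives $N=\sum_{e\in Z_f}\lambda_ep_e$. For $e\neq f$, the flow from Step~3 gives $\lambda_ea_e\in\F a_f$, and hence $\lambda_e=0$.

\textit{Proof of (c).} Let $a$ span the image of $N$. All $\mu_j$ vanish, because otherwise two private triangles would give independent vectors~\eqref{eqtri}. If all vectors $Nz_\Delta$ are zero, we let $f$ be any edge. Otherwise, $a$ is supported on a private triangle, and we let $f$ be an edge of this triangle joining two vertices of the support. In both cases, $Nz_\Delta=0$ for all private triangles avoiding $f$, by Step~1. So $N=\sum_{e\in Z_f}\lambda_ep_e$ by Step~2. By Step~3, the image of $N$ contains all the vectors $\lambda_ea_e$, and only one of them can be non-zero.

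\textit{Proof of (d).} For a private triangle $\Delta$ of a graph other than $G_j$, we have $Nz_\Delta\in\A_j$, so $Nz_\Delta=0$ by Step~1. By Step~2, $N$ is congruent modulo $W_j+\F M_j$ to a sum of terms $\lambda_ep_e$ over the common edges $e\notin G_j$. For such an edge, the flow from Step~3 gives $\lambda_ea_e\in\A_j$. But $a_e$ involves a vector $g_s'$ or $g_s''$ that does not occur in $G_j$, so $\lambda_e=0$.
\end{proof}

\begin{lem}\label{lemconcise}
The tensor $T$ becomes a concise $r\times r\times r$ tensor after deleting some slices that are linear combinations of the remaining ones. The positions of these slices depend neither on $\F$ nor on the defects.
\end{lem}

\begin{proof}
By Lemma~\ref{lemslices}(a), we get a basis of the $3$-slices by deleting $p_e$ for one private edge in each graph.

A relation among the $2$-slices is a functional $\varphi\in\B^*$ annihilating all $p_e$ and $M_j$. This means that $\varphi$ vanishes on $\B_0$ and $(\varphi(\beta_e))$ is a flow. So we get a basis of $r$ slices by deleting those indexed by $\beta_e$ with $e\notin\tau$.

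Similarly, $\varphi\in\A^*$ is a relation among the $1$-slices if and only if it vanishes on $\A_0$ and the vector $x_e=\varphi(\alpha_e)$ is orthogonal to all circulations on each $G_j$. The vectors $x_e=\psi(a_e)$ with $\psi\in\A_0^*$ have this property, and they take arbitrary values on the basic edges. Suppose that $x$ has this property and vanishes on the basic edges. The two cycles of common edges in $G_j$ give $x_{[\circ]}=0$ and $x_{[i]}=x_{[k]}+\theta_jx_{[l]}$. By Observation~\ref{obsconf}, $x$ vanishes on all common edges. So it vanishes on a spanning tree of each graph, and $x=0$. Hence we get a basis of $r$ slices by deleting those indexed by $\alpha_e$ with $e$ basic.
\end{proof}

Such deletions change neither the border rank nor the possible orders of decompositions, so we continue to work with $T$.

\begin{lem}\label{lemyes}
If the configuration has a deformation, then $T$ has border rank at most $r$.
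\end{lem}

\begin{proof}
Let $(V_s)$ be a deformation at scale $t$, and put $V_\circ=0$. We lift the vectors of the common edges by setting $A_{[s]'}=g_s'$, $A_{[s]''}=g_s''$, and $A_{[s]}=V_s-g_s'-g_s''$. We put $B_e=b_e$ for all $e\notin\tau$.

Let $(i,k,l)$ be the $j$th triple. Let $\A_j'$ be the $\Oc$-module generated by $V_k$, $V_l$, and the eleven adjoined basis vectors of $\A_0$ that occur in $G_j$. The reductions of these $13$ generators form a basis of $\A_j$. For each private edge $e$ of $G_j$, we choose a lift $A_e\in\A_j'$ of $a_e$. Then the $A_e$ with $e\in\tau_j$ form a basis of $\A_j'$. We have $A_e\in\A_j'$ for all edges $e\neq[i]$ of $G_j$, and~\eqref{eqdef} gives $A_{[i]}-tD_j\in\A_j'$ for some lift $D_j$ of $d_j$. So there are unique vectors $B_e$ over $\Oc$, for $e\in\tau_j$, such that
$$\sum_{e\in G_j}A_e\otimes B_e=tD_j\otimes b_{[i]}.$$
Reducing modulo $\eps$ and comparing with~\eqref{eqrel}, we see that $\overline{B_e}=b_e$. Let $c_e$ be the sum of $\gamma_j$ over all $j$ with $e\in G_j$. Since $t^2\in\eps t\Oc$, we get
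$$\sum_{e\in Z}(A_e+t\alpha_e)\otimes(B_e+t\beta_e)\otimes(c_e+t\gamma_e)\equiv tT\pmod{\eps t}.$$
Up to a unit factor, this is an approximate decomposition with $r$ terms.
\end{proof}

The converse is the main point of the proof.

\begin{lem}\label{lemno}
If $T$ has an approximate decomposition with $r$ terms and of order $h$, then the configuration has a deformation at a scale $t$ that divides $\eps^h$.
\end{lem}

\begin{proof}
\textit{Step 1. The limit of the span.} Let $\sum_{\nu=1}^r A_\nu\otimes B_\nu\otimes C_\nu=\eps^hT'$, where $T'$ is a lift of $T$. Since $\dim L=r$, the $3$-slices of $T'$ span a space of dimension at least $r$ over $\F((\eps))$. So the matrices $X_\nu=A_\nu\otimes B_\nu$ form a basis of this space. Moving powers of $\eps$ to $C_\nu$, we can assume that $\overline{A_\nu}$ and $\overline{B_\nu}$ are non-zero. Let $\Lambda$ be the set of matrices over $\Oc$ in this space. By Lemma~\ref{lemlift}(3), we have $\overline\Lambda=L$, and the $3$-slices of $T'$ generate $\Lambda$. Hence
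\begin{equation}\label{eqorder}
\eps^h\Lambda\subseteq\Oc X_1+\ldots+\Oc X_r.
\end{equation}

\textit{Step 2. The limits of the terms.} By Lemma~\ref{lemslices}(c), we can rescale so that, for each $\nu$, there is an edge $e$ with $\overline{A_\nu}=a_e$ and $\overline{B_\nu}=b_e$. Suppose that two indices $\nu\neq\nu'$ give the same $e$. Take $\varphi\in\A^*$ and $\psi\in\B^*$ with $\varphi(a_e)=\psi(b_e)=1$, and rescale by units so that $\varphi$ equals $1$ at $A_\nu,A_{\nu'}$ and $\psi$ equals $1$ at $B_\nu,B_{\nu'}$. Since $X_\nu\neq X_{\nu'}$, we can write $A_{\nu'}-A_\nu=\eps^\kappa Y$ and $B_{\nu'}-B_\nu=\eps^\kappa Y'$, where $\kappa\geqslant1$ and $Y,Y'$ are vectors over $\Oc$ whose reductions are not both zero. The reduction of $\eps^{-\kappa}(X_{\nu'}-X_\nu)\in\Lambda$ is
$$\overline Y\otimes b_e+a_e\otimes\overline{Y'}.$$
By Lemma~\ref{lemslices}(b), it is a multiple of $p_e$, and it is zero because $\varphi(\overline Y)=\psi(\overline{Y'})=0$. Applying $\psi$ and $\varphi$ separately, we get $\overline Y=0$ and $\overline{Y'}=0$, a contradiction.

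As there are $r$ terms and $r$ edges, we can index the terms by the edges so that $\overline{A_e}=a_e$ and $\overline{B_e}=b_e$.

\textit{Step 3. The relation of one graph.} Fix $j$, and let $\Lambda_j$ be the set of matrices over $\Oc$ in the $\F((\eps))$-span of the $48$ matrices $X_e$ with $e\in G_j$. Let $X\in\Lambda_j$, and let $z$ be a flow vanishing on $G_j$. By Lemma~\ref{lemlift}(2), $z$ has a lift $z'$ that vanishes at $B_e$ for all $e\in G_j\setminus\tau_j$. Then $Xz'$ is a combination of the $A_e$ with $e\in\tau_j$, and Lemma~\ref{lemlift}(1) gives $\overline Xz\in\A_j$. By Lemma~\ref{lemslices}(d), we have $\overline{\Lambda_j}\subseteq W_j+\F M_j$. Both spaces have dimension $48$, so they are equal.

Therefore $M_j$ has a lift $M_j'=\sum_{e\in G_j}x_eX_e$ with $x_e\in\F((\eps))$. Not all $x_e$ lie in $\Oc$, since $M_j\notin W_j$. Let $t_j\in\eps\Oc$ be the inverse of an $x_e$ of the least valuation, and put $\lambda_e=t_jx_e\in\Oc$. Then
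\begin{equation}\label{eqgadget}
\sum_{e\in G_j}\lambda_eA_e\otimes B_e=t_jM_j'.
\end{equation}
The reduction of~\eqref{eqgadget} is a relation among the $p_e$ in which some coefficient is $1$, so $\overline{\lambda_e}=1$ for all $e\in G_j$ by Lemma~\ref{lemslices}(a). Also, $t_j$ divides $\eps^h$ by~\eqref{eqorder}.

\textit{Step 4. Relations among vectors.} Let $(i,k,l)$ be the $j$th triple. The auxiliary edges of $G_j$, together with $[k]$ and $[l]$, form a spanning tree $\sigma_j$. Since circulations extend to flows, the $b_e$ with $e\in G_j\setminus\sigma_j$ are linearly independent. Let $f$ be $[i]$ or $[\circ]$, and let $z$ be a flow with $z_f=1$ that vanishes on the other edges of $G_j\setminus\sigma_j$. We lift $z$ to a functional that equals $\lambda_f^{-1}$ at $B_f$ and vanishes at $B_e$ for these other edges. Applying~\eqref{eqgadget} to it, we get
\begin{equation}\label{eqcycle}
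A_f+\sum_{e\in\sigma_j}\rho_eA_e\equiv t_j\Bigl(z_{[i]}d_j+\sum_{e\in G_j}z_e\alpha_e\Bigr)\pmod{\eps t_j},
\end{equation}
where $\rho_e\in\Oc$ is a lift of $z_e$. For $f=[i]$, we have $z_{[k]}=-1$ and $z_{[l]}=-\theta_j$. For $f=[\circ]$, we have $z_{[k]}=z_{[l]}=0$.

\textit{Step 5. The scales agree.} Let $t$ be one of the $t_j$ of the least valuation. Let $\omega\in\A^*$ be the coordinate at $\alpha_{[\circ]}$. We choose its lift $\omega'$ that vanishes at $A_e$ for all basic edges $e$, and we put $w_s=\omega'(A_{[s]})$. For $f=[i]$, the congruence~\eqref{eqcycle} gives
$$w_i+\rho_{[k]}w_k+\rho_{[l]}w_l\in\eps t\Oc.$$
It follows that $w_s\in\eps t\Oc$ for all $s\in I$. Indeed, otherwise we could divide the vector $(w_s)_{s\in I}$ by a coordinate of the least valuation and reduce modulo $\eps$, and the result would contradict Observation~\ref{obsconf}. Now we apply $\omega'$ to~\eqref{eqcycle} with $f=[\circ]$ and get $w_\circ\equiv t_j$ modulo $\eps t$. Since $w_\circ$ does not depend on $j$, we have $t_j\equiv t$ modulo $\eps t$ for all $j$.

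\textit{Step 6. The deformation.} Let $\pi:\A\to\F^3$ be the coordinate projection, and let $\pi'$ be its lift that vanishes at $A_e$ for all auxiliary edges $e$. Then $V_s=\pi'(A_{[s]})$ is a lift of $v_s$. Applying $\pi'$ to~\eqref{eqcycle} with $f=[i]$ and using Step~5, we get
$$V_i+\rho_{[k]}V_k+\rho_{[l]}V_l\equiv td_j\pmod{\eps t},$$
which is the condition~\eqref{eqdef}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
We take the local system of Lemma~\ref{lemlocal}, its configuration, and the tensor $T$ of Definition~\ref{deft}. Let $\mathcal{T}(y)$ be the concise tensor given by Lemma~\ref{lemconcise}. All these constructions take polynomial time and do not depend on $\F$, and $y$ occurs only in the defects. The equivalence of (1) and (2) follows from Lemmas~\ref{lemlocal}, \ref{lemconf}, \ref{lemyes}, and~\ref{lemno}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thorder}]
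Consider the local system
$$\xi_1=-\xi_0^2,\quad\ldots,\quad\xi_n=-\xi_{n-1}^2,\quad\xi_n=t.$$
Its configuration has $3n+8$ labels and $6n+8$ triples, so~\eqref{eqr} gives $r=225n+315$. The system has a solution with $\xi_0=\eps$, so the corresponding concise tensor has border rank $r$. In any solution, $t$ equals $\xi_0^{2^n}$ times a unit, and so $t$ is divisible by $\eps^{2^n}$. By Lemmas~\ref{lemconf} and~\ref{lemno}, every approximate decomposition with $r$ terms has order at least $2^n$.
\end{proof}

\section{Tensor rank over commutative rings}

In this section, we prove Theorem~\ref{thring}. We use a variant of the incomplete matrix of Shitov~\cite{Shi} and, as in that paper, Derksen's passage from matrix completion to tensor rank~\cite{Derk}. The argument in~\cite{Shi} goes through the field of fractions. Instead, we find solutions over localizations of $\Sc$ and show that they glue.

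Introducing new variables, we can assume that the given equations have the forms $x_c=x_a+x_b$, $x_c=x_ax_b$, and $x_a=\rho$ with $\rho\in\Rc$, and that no variable occurs in two equations of the last form. Let $x_1,\ldots,x_n$ be the variables, and let $e_1,e_2,e_3$ be the standard basis of $\mathbb{Z}^3$.

\begin{defn}
The rows of the incomplete matrix $B$ are indexed by the triples over $\{0,1,x_1,\ldots,x_n\}$ that contain $1$. Its columns are indexed by the triples over $\{0,-1,x_1,\ldots,x_n\}$ that contain $-1$, and by the vectors $e_i$ and $e_i-e_k$ with $i\neq k$. We put $B(u|v)=u\cdot v$ whenever this dot product is a constant in $\mathbb{Z}[x_1,\ldots,x_n]$. For the equations of the three forms, we put, respectively,
$$B(x_a,x_b,1\,|\,{-1},-1,x_c)=0,\quad B(x_a,x_c,1\,|\,x_b,-1,0)=0,\quad B(x_a,0,1\,|\,1,0,0)=\rho.$$
All other entries are \textit{unspecified}.
\end{defn}

The matrix with entries $u(\xi)\cdot v(\xi)$ is a completion of $B$ if and only if $\xi$ is a solution of the equations. For a matrix $X$ of the same size as $B$, let $E(X)$ be its submatrix with rows and columns $e_1,e_2,e_3$. Note that $E(B)$ is the identity matrix. We call a matrix \textit{simple} if it has the form $a\otimes b$.

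\begin{lem}\label{lemcompl}
Let $Y_1,Y_2,Y_3$ be simple matrices over an $\Rc$-algebra whose sum is a completion of $B$. Then the matrices $E(Y_\nu)$ have trace one and pairwise products zero. Moreover, the equations have a solution $\xi$ over this algebra such that $Y_\nu(u|v)=u(\xi)^\top E(Y_\nu)\,v(\xi)$ for all $\nu,u,v$.
\end{lem}

\begin{proof}
Write $Y_\nu=a_\nu\otimes b_\nu$, and let $G=(a_\nu(e_i))$ and $H=(b_\nu(e_i))$ be the $3\times3$ matrices with rows indexed by $i$. We have $GH^\top=\mathrm{Id}$, so $H^\top G=\mathrm{Id}$, which gives the first assertion. Put
$$P_u=H\,(a_1(u),a_2(u),a_3(u))^\top,\qquad Q_v=G\,(b_1(v),b_2(v),b_3(v))^\top.$$
Then $P_u\cdot Q_v=B(u|v)$ at all specified positions, and $P_{e_i}=Q_{e_i}=e_i$. So the constant coordinates of $u$ and $v$ are equal to the corresponding coordinates of $P_u$ and $Q_v$.

Fix a variable $x$, and let $\{i,k,l\}=\{1,2,3\}$. Let $\xi_{ik}$ be the $i$th coordinate of $P_{xe_i+e_k}$. A column $v$ with $v_i=-1$ and $v_k=x$ is orthogonal to the row $xe_i+e_k$, so the $k$th coordinate of $Q_v$ is $\xi_{ik}$. A row $u$ with $u_i=x$ and $u_k=1$ is orthogonal to the column $xe_k-e_i$, so the $i$th coordinate of $P_u$ is $\xi_{ik}$ as well. Now the row $xe_i+e_k+e_l$ gives $\xi_{ik}=\xi_{il}$. The row $xe_i+xe_k+e_l$ is orthogonal to the column $e_i-e_k$, which gives $\xi_{il}=\xi_{kl}$. So all the $\xi_{ik}$ are equal, and we assign their common value to $x$.

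We have found $\xi$ such that $P_u=u(\xi)$ and $Q_v=v(\xi)$ for all $u,v$, so $\xi$ is a solution. The values $a_\nu(u)$ and $b_\nu(v)$ are the coordinates of $G^\top u(\xi)$ and $H^\top v(\xi)$, and the formula for $Y_\nu$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thring}]
Let $B$ have $q$ unspecified entries, and put $r=q+3$. The $3$-slices of $T$ are the $q$ matrix units at these entries and the matrix $M$ obtained from $B$ by filling them with zeros. If $\xi$ is a solution over $\Sc$, then the completion $(u(\xi)\cdot v(\xi))$ is a sum of three simple matrices. All slices are combinations of these three matrices and the $q$ units, so $T$ has rank at most $r$.

Conversely, let all $3$-slices of $T$ be $\Sc$-linear combinations of simple matrices $X_1,\ldots,X_r$. Let $C$ be the $q\times r$ matrix of coefficients that expresses the $q$ units. Looking at the unspecified positions, we see that $C$ has a right inverse. For a three-element set $J\subset\{1,\ldots,r\}$, let $g_J$ be the minor of $C$ on the columns outside $J$. By the Cauchy--Binet formula, the $g_J$ generate the unit ideal of $\Sc$.

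\textit{Step 1. Local solutions.} Over $\Sc[1/g_J]$, every $X_\nu$ is, modulo the $q$ units, a combination of the three matrices with indices in $J$. So is $M$. Hence some multiples $Y_1,Y_2,Y_3$ of these three matrices sum to a completion of $B$, and Lemma~\ref{lemcompl} gives a solution $\xi^J$ over $\Sc[1/g_J]$. The three multipliers are invertible because the $E(Y_\nu)$ have trace one. It follows that every linear combination $X$ of $X_1,\ldots,X_r$ satisfies
\begin{equation}\label{eqloc}
X(u|v)=u(\xi^J)^\top E(X)\,v(\xi^J)\qquad\text{at all specified positions }(u,v).
\end{equation}

\textit{Step 2. Gluing.} We compare $\xi^J$ and $\xi^{J'}$ over $\Sc[1/(g_Jg_{J'})]$. Let $\delta$ be the difference of the values that they give to a variable $x$. Let $Y_1,Y_2,Y_3$ be as in Step~1, and put $E=E(Y_\nu)$. We subtract the equalities~\eqref{eqloc} for $J$ and $J'$ with $X=Y_\nu$. For $\{i,k,l\}=\{1,2,3\}$, the position $(xe_i+e_k,\,e_k)$ gives $\delta E_{ik}=0$, and then the position $(xe_i+xe_k+e_l,\,e_i-e_k)$ gives $\delta E_{ii}=\delta E_{kk}$. So $\delta E(Y_\nu)=s_\nu\,\mathrm{Id}$ for some scalar $s_\nu$. Multiplying by $E(Y_{\nu'})$ with $\nu'\neq\nu$ and taking the trace, we get $s_\nu=0$. Since the three matrices $E(Y_\nu)$ sum to the identity, we have $\delta=0$.

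Thus the solutions $\xi^J$ agree on the overlaps of an open cover of $\operatorname{Spec}\Sc$. They come from a single vector $\xi\in\Sc^n$, and $\xi$ satisfies the equations because it does so over every $\Sc[1/g_J]$.
\end{proof}

\end{document}
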